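\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{\dim_{\mathrm H}}
\newcommand{\Fd}{\dim_{\mathrm F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Almost every self-conformal set is a Salem set}
\author{Claude}
\date{Autonomous unpublished manuscript}

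\begin{document}

\begin{abstract}
Let $F\subset\R$ be the attractor of finitely many smooth contractions. We prove that for almost every choice of the contractions, in the sense of prevalence, $F$ is a Salem set: its Fourier dimension equals its Hausdorff dimension. The maps may overlap in any way, and they may be taken to be entire functions arbitrarily close to a prescribed self-similar system. We also prove that for almost every system, every self-conformal measure has the largest Fourier decay exponent that its correlation dimension allows. The proof bounds high moments of the Fourier transform over finite dimensional spaces of polynomial perturbations, by means of a transversality estimate for signed sums of many points of $F$.
\end{abstract}

\maketitle

\section{Introduction and the main result}

A compact set $F\subset(0,1)$ is a \emph{set of multiplicity} if some trigonometric series, with coefficients not all zero, converges to zero at every point of $[0,1]\setminus F$. Otherwise it is a \emph{set of uniqueness}. The usual way to produce such a series is to find a probability measure $\mu$ on $F$ whose Fourier transform
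$$\widehat\mu(\xi)=\int e(\xi x)\,d\mu(x),\qquad e(x):=e^{-2\pi ix},$$
tends to zero at infinity, and to take the Fourier series of $\mu$; see \cite{KL}. The next question is how fast the coefficients can decay, and here the size of $F$ imposes a ceiling. The \emph{Fourier dimension} and the \emph{correlation dimension} of $\mu$ are
\begin{align*}
\Fd\mu&:=\sup\{t\in[0,1]:\widehat\mu(\xi)=O(|\xi|^{-t/2})\},\\
\dim_2\mu&:=\liminf_{\rho\to0}\frac{\log\int\mu(B(x,\rho))\,d\mu(x)}{\log\rho},
\end{align*}
and one always has
\begin{equation}\label{eq:ceiling}
\Fd\mu\le\dim_2\mu\le\Hd\supp\mu,
\end{equation}
see \cite{Mattila}. Let $\Fd F$ be the supremum of $\Fd\mu$ over the probability measures on $F$. When $\Fd F=\Hd F$, the set $F$ is called a \emph{Salem set}.

Salem \cite{Salem} found the first such sets of fractional dimension by a random construction, and many other random examples are now known \cite{Kahane,Bluhm,ShSu}. Deterministic ones come from Diophantine approximation \cite{Kaufman2} and from specially designed Moran constructions \cite{LSX}. These constructions all bring in new randomness or new arithmetic data at each scale.

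The Cantor sets of dynamics are different, because finitely many maps determine them at every scale. For self-similar sets the qualitative picture is complete. Salem and Zygmund \cite{SZ} settled the symmetric Cantor sets. Li and Sahlsten \cite{LS} proved multiplicity whenever two contraction ratios have incommensurable logarithms, with logarithmic Fourier decay under a Diophantine condition. Br\'emont \cite{Bremont} and Varj\'u and Yu \cite{VY} dealt with the remaining cases. Solomyak \cite{Solomyak} obtained power decay, with a very small exponent, for most contraction ratios, while Baker and Banaji \cite{BB2} showed that the decay can be arbitrarily slow. For nonlinear maps, power decay goes back to Kaufman \cite{Kaufman1}, and it is now known in great generality \cite{JS,BD,SS,ARW,BS,BB1}.

The true exponent has remained unknown. The theorems just quoted give exponents that are small or not explicit. Explicit ones have been obtained in special settings \cite{MS,BY,LeS}, but to our knowledge none of them reaches the ceiling \eqref{eq:ceiling}. Numerical experiments by Wormell, reported in \cite[Figure 1]{Survey}, suggest that nonlinear systems may come close to it. The nearest rigorous result that we know of is due to Ekstr\"om \cite{Ekstrom}: a Borel set of Hausdorff dimension $s$ has a $C^{m+\alpha}$-diffeomorphic image of Fourier dimension at least $s/(m+\alpha)$. This yields Salem attractors for systems of $C^1$ maps, but the bound degenerates as the smoothness grows. We know of no earlier proof that any system of $C^\infty$ contractions of the line has a Salem attractor of dimension strictly between $0$ and $1$. We show that almost all systems have Salem attractors.

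Let $I=[0,1]$ and $\cA=\{1,\dots,k\}$ with $k\ge2$. Let $\cX$ be the open subset of $C^\infty(I)^k$ consisting of the tuples $f=(f_j)_{j\in\cA}$ with $f_j(I)\subset(0,1)$ and $0<|f_j'|<1$ on $I$. Each $f\in\cX$ has an attractor, or \emph{self-conformal set}, which is the unique non-empty compact set $F_f\subset I$ with
$$F_f=\bigcup_{j\in\cA}f_j(F_f).$$
Write $E_D$ for the space of $k$-tuples of polynomials of degree at most $D$. We call a Borel set $\cN\subset\cX$ \emph{$D$-null} if $\{h\in E_D:f+h\in\cN\}$ has Lebesgue measure zero for \emph{every} $f\in C^\infty(I)^k$. A set is \emph{negligible} if it is a countable union of sets, each of which is $D$-null for some $D$. Negligible sets are shy in the sense of Hunt, Sauer and Yorke \cite{HSY}.

\begin{theorem}\label{thm:set}
For all $f\in\cX$ outside a negligible set, $F_f$ is a Salem set.
\end{theorem}

For a concrete reading of the theorem, take any $f\in\cX$, for example a self-similar system, and let $\delta>0$ be small. Replace $f_j$ by
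$$x\mapsto f_j(x)+\sum_{i\ge0}\theta_{j,i}\,x^i,$$
where the $\theta_{j,i}$ are independent and uniform on $[-\delta/i!,\delta/i!]$. Conditioning on the coefficients with $i>D$ shows that this random system avoids any $D$-null set almost surely. Hence its attractor is almost surely a Salem set. If the $f_j$ are affine, the new maps are entire functions.

The natural measures on $F_f$ also reach their ceiling. For $p\in(0,\infty)^k$ and $s\in\R$ there is a unique probability measure $\mu=\mu_{f,p,s}$ on $I$ such that, for some $P\in\R$,
\begin{equation}\label{eq:gibbs}
\sum_{j\in\cA}p_j\int\varphi(f_j(x))\,|f_j'(x)|^s\,d\mu(x)=e^P\int\varphi\,d\mu\qquad\text{for all }\varphi\in C(I),
\end{equation}
see \cite{FanLau}. If $s=0$ and $p$ is a probability vector, this is the self-conformal measure $\mu=\sum_jp_jf_j\mu$.

\begin{theorem}\label{thm:measure}
For all $f\in\cX$ outside a negligible set, we have
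$$\Fd\mu_{f,p,s}=\dim_2\mu_{f,p,s}\qquad\text{for all }p\in(0,\infty)^k\text{ and all }s\in\R.$$
\end{theorem}

Neither theorem requires a separation condition. If one accepts an arbitrarily small loss in the exponent, finitely many parameters are enough.

\begin{theorem}\label{thm:poly}
Let $f^0\in\cX$ and $0<t<\Hd F_{f^0}$. Then there are an integer $D$ and a $C^3$-neighbourhood $U$ of $f^0$ in $\cX$ such that $\Fd F_f\ge t$ for all $f\in U$ outside a $D$-null set.
\end{theorem}

For instance, the middle third Cantor set has Fourier dimension zero, but almost every small perturbation of its two maps by polynomials of a suitable fixed degree produces a set of Fourier dimension at least $0.63$.

\begin{remark}
Suppose that the intervals $f_j(I)$ are disjoint, and let $s=\Hd F_f$. The normalised $s$-dimensional Hausdorff measure $\mu$ on $F_f$ is Ahlfors regular \cite[Chapter 5]{Falconer} and satisfies \eqref{eq:gibbs} with $p_j=1$. For almost every such system, Theorem \ref{thm:measure} therefore gives
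$$\widehat\mu(\xi)=O_\eps(|\xi|^{-s/2+\eps})\qquad\text{for all }\eps>0.$$
Mockenhaupt's restriction theorem \cite{Mock} then shows that $\varphi\mapsto\widehat{\varphi\mu}$ is bounded from $L^2(\mu)$ to $L^r(\R)$ for $r>4/s-2$. Convolving $\mu$ with a measure of finite energy shows that $E+F_f$ has positive Lebesgue measure for every compact set $E$ with $\Hd E>1-s$.
\end{remark}

Like Salem \cite{Salem}, we estimate the $2q$-th moment of $\widehat\mu(\xi)$ for large $q$. In his construction each level has its own random parameters, which is impossible here. Instead we use the same finitely many parameters again inside every cylinder. The key fact, Proposition \ref{prop:trans}, concerns a signed sum of $2q$ points in a cylinder of length $r$. Unless the points pair off, some polynomial perturbation moves this sum at speed at least a constant times $r$. This gives square root cancellation among the subcylinders at relative scale $\rho$, at the cost of a factor $\sqrt q\log(1/\rho)$. For small $\rho$ the cost is affordable and the estimate can be iterated.

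Several ingredients are borrowed. We decompose the measure by stopping times as in \cite{LS}. Integration by parts in the parameter is taken from the transversality method, in particular from Peres and Schlag \cite{PS}. The passage from vanishing off-diagonal terms to a square function is the biorthogonality argument of C\'ordoba \cite{Cordoba} and Fefferman. Perturbing a map where orbits do not return quickly is a familiar way to make transversality generic, used for instance by Tsujii \cite{Tsujii}.

Our theorems do not identify a single explicit Salem attractor. They also leave open the exact Fourier dimension in fixed finite dimensional families, such as limit sets of Schottky groups, and the optimal decay beyond $|\xi|^{-1/2}$ for heavily overlapping systems.

\medskip
\noindent\textbf{Organisation of the paper.} Section \ref{sec:trans} states the transversality estimates. Section \ref{sec:decay} deduces the three theorems from them. The estimates themselves are proved in Section \ref{sec:prooftrans}.

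\section{Transversality for sums of many points}\label{sec:trans}

For a word $u=u_1\dots u_N$ with letters in $\cA$, write $|u|=N$, $u|\ell=u_1\dots u_\ell$ and
$$f_u:=f_{u_1}\circ\dots\circ f_{u_N},\qquad r_u(f):=\max_I|f_u'|.$$
We fix a reference system $f^0\in\cX$ and abbreviate $r_u:=r_u(f^0)$. All neighbourhoods in $\cX$ are open in the $C^3$ topology. Choose $\lambda<1$ and a neighbourhood $U_0$ of $f^0$ on which $\|f\|_{C^3}$ is bounded, $|f_j'|\le\lambda$, and $|f_j'|$ is bounded away from zero. Unless we say otherwise, the constants $c,C,C_0,C_1,\dots$ and the implied constants depend only on $U_0$ and $\lambda$.

We recall the usual distortion estimates, valid for $f\in U_0$ and all words $u,w$. Write $\log|f_u'|$ as a sum of $|u|$ terms and differentiate twice. The resulting series are dominated by geometric ones, so
\begin{equation}\label{eq:nonlin}
\gamma_u:=f_u''/f_u'\quad\text{satisfies}\quad|\gamma_u|+|\gamma_u'|\le C.
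\end{equation}
Hence there is $C_0\ge1$ such that
\begin{equation}\label{eq:dist}
C_0^{-1}r_u(f)\le|f_u'|\le r_u(f),\qquad C_0^{-1}r_u(f)r_w(f)\le r_{uw}(f)\le r_u(f)r_w(f).
\end{equation}
By induction on $|u|$ we also have, on $I$,
\begin{equation}\label{eq:close}
|f_u-f^0_u|\le C\|f-f^0\|_{C^0},\qquad\big|\log|f_u'|-\log|(f^0_u)'|\big|\le C|u|\,\|f-f^0\|_{C^1}.
\end{equation}

For $0<\rho<1/4$, let $\cW_\rho$ be the set of words $w$ such that $r_w\le\rho$, while no proper prefix of $w$ has this property. Every infinite word has exactly one prefix in $\cW_\rho$, and $c\rho\le r_w\le\rho$ for $w\in\cW_\rho$. We sort these words by position. Define the \emph{index} of $w\in\cW_\rho$ and the \emph{cell} of an index by
$$\iota(w):=\lfloor f^0_w(0)/\rho\rfloor\in\{0,\dots,\lfloor1/\rho\rfloor\},\qquad Q_\iota:=[(\iota-1)\rho,(\iota+2)\rho]\cap I.$$
Then $f_w^0(I)\subset Q_{\iota(w)}$. When the maps overlap, many words may have the same index.

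Given $y\in I$ and words $v_1,\dots,v_{2q}$, consider the function of $f$
\begin{equation}\label{eq:Phi}
\Phi(f):=\sum_{i=1}^{2q}\epsilon_if_{v_i}(y),\qquad\epsilon_1=\dots=\epsilon_q=1,\quad\epsilon_{q+1}=\dots=\epsilon_{2q}=-1.
\end{equation}
We write $\partial_h$ for the derivative with respect to $f$ in the direction $h\in C^\infty(I)^k$. A tuple of indices $(\iota_1,\dots,\iota_{2q})$ is \emph{paired} if its last $q$ entries are a rearrangement of its first $q$ entries.

\begin{prop}\label{prop:trans}
There is a constant $C_1$ with the following property. For every $q\in\N$ and $0<\rho<1/4$ there are $m,D\in\N$, a number $c_1>0$, a neighbourhood $U\subset U_0$ of $f^0$, and for each $B\in\cA^m$ a partition $\cP_B$ of the set of indices into at most $C_1\log(1/\rho)$ classes, such that the following holds.

Let $u$ be a word of length greater than $m$ that ends with $B$. For $1\le i\le2q$, let $v_i$ be a word that begins with $uw_i$, where $w_i\in\cW_\rho$. Suppose that $\iota(w_1),\dots,\iota(w_{2q})$ lie in one class of $\cP_B$ and are not paired. Then for all $y\in I$ and $f\in U$,
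$$\max\big\{|\partial_h\Phi(f)|:h\in E_D,\ \|h\|_{C^2}\le1\big\}\ge c_1\,r_u(f).$$
\end{prop}

Two features matter. The degree $D$ does not depend on the length of $u$, and $C_1$ does not depend on $q$ or $\rho$. To integrate by parts we also need upper bounds. From now on we fix Euclidean coordinates on $E_D$, and $\partial^\alpha$ denotes differentiation in these coordinates.

\begin{prop}\label{prop:smooth}
Let $f\in C^\infty(I)^k$, let $K$ be a compact subset of $\{h\in E_D:f+h\in U_0\}$, and let $q\in\N$ and $s_0>0$. There are constants $C_\alpha$, depending on these data, such that the following hold for $h\in K$, $y\in I$ and all words of length at most $n$, where $n\ge1$.
\begin{enumerate}
\item If $v_1,\dots,v_{2q}$ all begin with $u$, then $|\partial^\alpha\Phi(f+h)|\le C_\alpha n^{|\alpha|}r_u(f+h)$.
\item If $|s|\le s_0$, then $\big|\partial^\alpha|(f+h)_v'(y)|^s\big|\le C_\alpha n^{|\alpha|}|(f+h)_v'(y)|^s$.
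\end{enumerate}
\end{prop}

\section{Proof of the Fourier decay}\label{sec:decay}

\subsection{Symbolic notation}
Let $\Sigma=\cA^\N$, and let $[u]\subset\Sigma$ be the set of sequences that begin with $u$. The coding map $\pi_f:\Sigma\to F_f$ is given by $\pi_f(\omega)=\lim_nf_{\omega|n}(0)$. We say that a probability measure $\nu$ on $\Sigma$ is \emph{dominated} by a finite measure $\nu^*$ on $\Sigma$ if
\begin{equation}\label{eq:dom}
\nu[uw]\le\nu[u]\,\nu^*[w]\qquad\text{for all words }u,w.
\end{equation}
For $T\ge2$, let $n=n(T)$ be the least integer with $\lambda^n\le T^{-2}$, so that $n=O(\log T)$.

\subsection{Reduction to exponential sums}
Since $|\widehat\mu|$ is even, it is enough to consider $\xi\in[T,2T]$, where $T$ is a power of $2$. For $f\in U_0$ and any probability measure $\nu$ on $\Sigma$ we have
\begin{equation}\label{eq:red1}
\widehat{\pi_f\nu}(\xi)=\sum_{v\in\cA^n}\nu[v]\,e(\xi f_v(0))+O(T^{-1}).
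\end{equation}
For $\mu=\mu_{f,p,s}$, iterating \eqref{eq:gibbs} gives
\begin{equation}\label{eq:red2}
\widehat\mu(\xi)=e^{-nP}\int\sum_{v\in\cA^n}p_v|f_v'(y)|^s\,e(\xi f_v(y))\,d\mu(y),\qquad p_v:=p_{v_1}\cdots p_{v_n}.
\end{equation}
The following moment bound covers both sums.

\begin{prop}\label{prop:moment}
Let $\nu$ be dominated by $\nu^*$, let $0<t<\dim_2(\pi_{f^0}\nu^*)$, and let $q\in\N$ and $0<\eps<1$. There are $D\in\N$ and a neighbourhood $U\subset U_0$ of $f^0$ with the following property.

Let $f\in C^\infty(I)^k$, and let $\chi$ be a smooth probability density with compact support in $\Omega=\{h\in E_D:f+h\in U\}$. Let $T\ge2$, and let $a_v$, $v\in\cA^n$, be smooth functions on $\Omega$ with
\begin{equation}\label{eq:amp}
|\partial^\alpha a_v|\le A_\alpha n^{|\alpha|}\nu[v]\qquad\text{on }\supp\chi,\text{ for all }\alpha.
\end{equation}
Then for $\xi\in[T,2T]$ and $y\in I$,
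$$\bigg(\int\Big|\sum_{v\in\cA^n}a_v(h)\,e\big(\xi(f+h)_v(y)\big)\Big|^{2q}\chi(h)\,dh\bigg)^{1/2q}\le C'\,T^{-(1-\eps)t/2}.$$
The constant $C'$ does not depend on $T,\xi,y$, and it depends on the functions $a_v$ only through the numbers $A_\alpha$.
\end{prop}

We prove this in the next two subsections. Note that $t<1$. Put $\mu^*=\pi_{f^0}\nu^*$ and fix $t'$ with $t<t'<\dim_2\mu^*$. Each point lies in at most four cells, so
\begin{equation}\label{eq:corr}
\sum_\iota\mu^*(Q_\iota)^2\le4\int\mu^*(B(x,3\rho))\,d\mu^*(x)\le C_*^2\rho^{t'}
\end{equation}
with $C_*$ independent of $\rho$. We fix a small $\rho$, to be specified in \eqref{eq:rho}, and take $m$, $D$, $U$ and the partitions $\cP_B$ from Proposition \ref{prop:trans}. By \eqref{eq:close} we can shrink $U$ so that, for all $T\ge2$,
\begin{equation}\label{eq:shrink}
r_u(f+h)\ge T^{-\eps/2}r_u\qquad\text{whenever }f+h\in U\text{ and }|u|\le n.
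\end{equation}
The proposition is trivial for bounded $T$, so we assume that $T$ is large. We write $O'(\cdot)$ for bounds whose constants have the same dependence as $C'$, and $\|\cdot\|$ for the norm of $L^{2q}(\chi\,dh)$.

\subsection{A square function estimate}
For $|u|\le n$ put
$$S_u(h):=\sum_{v\in\cA^n,\ v\text{ begins with }u}a_v(h)\,e\big(\xi(f+h)_v(y)\big).$$
Call $u$ \emph{active} if $|u|>m$ and $T^{1-\eps}r_u>1$. An active word satisfies $\lambda^{|u|}>T^{-1}$, so $|u|<n/2$. As $T$ is large, we then have $|uw|\le n$ for all $w\in\cW_\rho$, and
$$S_u=\sum_\iota S_{u,\iota},\qquad S_{u,\iota}:=\sum_{w\in\cW_\rho,\ \iota(w)=\iota}S_{uw}.$$

\begin{lemma}\label{lem:square}
For every active word $u$,
$$\|S_u\|\le C_1\sqrt q\,\log(1/\rho)\Big(\sum_\iota\|S_{u,\iota}\|^2\Big)^{1/2}+O'\big(T^{-1}\nu[u]\big).$$
\end{lemma}

\begin{proof}
Let $B$ consist of the last $m$ letters of $u$, and let $\cC$ be a class of $\cP_B$. Expand
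\begin{equation}\label{eq:expand}
\Big\|\sum_{\iota\in\cC}S_{u,\iota}\Big\|^{2q}=\sum_{\iota_1,\dots,\iota_{2q}\in\cC}\int\prod_{i\le q}S_{u,\iota_i}\prod_{i>q}\overline{S_{u,\iota_i}}\;\chi\,dh.
\end{equation}
By Minkowski's inequality in $L^q(\chi\,dh)$, the paired tuples contribute at most
$$q!\int\Big(\sum_{\iota\in\cC}|S_{u,\iota}|^2\Big)^q\chi\,dh\le q^q\Big(\sum_{\iota}\|S_{u,\iota}\|^2\Big)^q.$$

The other tuples contribute a sum of integrals
$$\int\psi(h)\,e\big(\xi\Phi(f+h)\big)\,dh,\qquad\psi=\chi\prod_{i\le q}a_{v_i}\prod_{i>q}\overline{a_{v_i}},$$
where $v_1,\dots,v_{2q}\in\cA^n$ satisfy the hypotheses of Proposition \ref{prop:trans}. On $\supp\chi$, the gradient $G$ of $h\mapsto\Phi(f+h)$ therefore has length at least a constant times $r_u(f+h)$. Let $X=G/|G|^2$. By Proposition \ref{prop:smooth}(1), every derivative of $X$ is bounded on $\supp\chi$ by a constant times a power of $n$ times $r_u(f+h)^{-1}$, where the constant and the power depend on the order of the derivative. Since $u$ is active, \eqref{eq:shrink} gives $\xi\,r_u(f+h)\ge T^{\eps/2}$.

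An integration by parts replaces $\psi$ by $(2\pi i\xi)^{-1}\operatorname{div}(\psi X)$. After $M$ such steps, \eqref{eq:amp} bounds the integral by
$$O'\Big(n^{C(M)}\,T^{-M\eps/2}\prod_{i=1}^{2q}\nu[v_i]\Big).$$
Take $M>4q/\eps$ and recall that $n=O(\log T)$. Summing over the words $v_i$, which all begin with $u$, we find that the tuples that are not paired contribute $O'(T^{-2q}\nu[u]^{2q})$ to \eqref{eq:expand}. Now take $2q$-th roots and sum over the classes of $\cP_B$.
\end{proof}

\subsection{Induction on scales}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
Put $\eta_u=T^{1-\eps}r_u$ and $A=A_0+1$. We claim that
\begin{equation}\label{eq:claim}
\|S_u\|\le A\,\nu[u]\,\eta_u^{-t/2}\qquad\text{whenever }m<|u|\le n.
\end{equation}
Summing \eqref{eq:claim} over the words of length $m+1$ gives the proposition.

We use downward induction on $|u|$. If $u$ is not active, which is always the case when $|u|=n$, then $\eta_u\le1$ and \eqref{eq:claim} follows from the trivial bound $\|S_u\|\le A_0\nu[u]$.

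Let $u$ be active. For $w\in\cW_\rho$ we have $\eta_{uw}\ge c\rho\,\eta_u$ by \eqref{eq:dist}. The cylinders $[w]$ with $\iota(w)=\iota$ are disjoint, and $\pi_{f^0}$ maps them into $Q_\iota$. So the induction hypothesis and \eqref{eq:dom} give
$$\|S_{u,\iota}\|\le A\,\nu[u]\,(c\rho\,\eta_u)^{-t/2}\sum_{\iota(w)=\iota}\nu^*[w]\le A\,\nu[u]\,(c\rho\,\eta_u)^{-t/2}\mu^*(Q_\iota).$$
Inserting this into Lemma \ref{lem:square} and using \eqref{eq:corr}, we obtain
$$\|S_u\|\le\kappa\,A\,\nu[u]\,\eta_u^{-t/2}+O'\big(T^{-1}\nu[u]\big),$$
where
\begin{equation}\label{eq:rho}
\kappa:=C_1C_*\,c^{-t/2}\sqrt q\,\rho^{(t'-t)/2}\log(1/\rho).
\end{equation}
The constants $C_1,C_*,c$ do not depend on $\rho$, so we could choose $\rho$ at the outset to make $\kappa\le1/2$. Finally $\eta_u^{-t/2}\ge T^{-1/2}$, so for large $T$ the error term is at most $\frac12\nu[u]\eta_u^{-t/2}$. This proves \eqref{eq:claim}.
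\end{proof}

\subsection{Almost sure bounds}
High moments allow us to control all frequencies and all weights at once. In the next lemma $\nu,t,\eps$ are as in Proposition \ref{prop:moment}. We take $q\ge(2k+8)/\eps$ and the corresponding $D$ and $U$, where $U$ may be replaced by any smaller neighbourhood of $f^0$.

\begin{lemma}\label{lem:BC}
Let $V\subset\R^{k+1}$ be a compact cube. For $T=2,4,8,\dots$ let
$$Z_T(f;\xi,y,z)=\sum_{v\in\cA^n}a_v(f;y,z)\,e(\xi f_v(y)),\qquad f\in U,\quad(\xi,y,z)\in[T,2T]\times I\times V.$$
Suppose that $Z_T$ is continuous, and that it is Lipschitz in $(\xi,y,z)$ with a constant that is $O(T)$ uniformly in $f$. Suppose also that, for each $f$ and $\chi$ as in Proposition \ref{prop:moment}, the functions $h\mapsto a_v(f+h;y,z)$ satisfy \eqref{eq:amp} with constants independent of $T,y,z$. Then for all $f\in U$ outside a $D$-null set,
$$\max_{\xi,y,z}|Z_T(f;\xi,y,z)|\le2\,T^{\eps-t/2}\qquad\text{for all large }T.$$
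\end{lemma}

\begin{proof}
The maximum is a continuous function of $f$, so the exceptional set is Borel. Fix $f$ and $\chi$ as in Proposition \ref{prop:moment}. Since $t<1$, that proposition and Markov's inequality show, for each $(\xi,y,z)$, that the event $|Z_T(f+h;\xi,y,z)|>T^{\eps-t/2}$ has probability $O'(T^{-q\eps})$ under $\chi\,dh$. There is a $T^{-2}$-net of $[T,2T]\times I\times V$ with $O(T^{2k+7})$ points. The probability that the event occurs at some point of the net is thus $O'(T^{-1})$, which is summable over dyadic $T$. Moving to the nearest point of the net changes $Z_T$ by $O(T^{-1})$. The Borel--Cantelli lemma now gives the claimed bound for $\chi\,dh$-almost every $h$. Countably many sets $\{\chi>0\}$ cover $\Omega$, so the bound holds for Lebesgue almost every $h\in\Omega$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
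Choose $t<t_1<t_2<\Hd F_{f^0}$ and a small $\delta>0$. The intervals $f^0_w(I)$, $w\in\cW_\delta$, cover $F_{f^0}$ and have length at most $\delta$. Let $\cV\subset\cW_\delta$ be a maximal set of words whose intervals are at mutual distance at least $\delta$. Then $|\cV|$ intervals of length $5\delta$ cover $F_{f^0}$, so $|\cV|\ge\delta^{-t_2}$ if $\delta$ is small.

Let $\nu$ be the law of the concatenation of a sequence of independent, uniformly chosen words of $\cV$. For $w\in\cV$ we have $|(f^0_w)'|\ge c\delta$, where we may take $c\le1$. The intervals given by concatenations of $i$ words of $\cV$ are therefore at mutual distance at least $(c\delta)^i$, and each has $\pi_{f^0}\nu$-measure $|\cV|^{-i}$. It follows that
$$\sup_x\pi_{f^0}\nu(B(x,\rho))=O_\delta(\rho^\sigma),\qquad\sigma=\frac{\log|\cV|}{\log(1/c\delta)}.$$
We fix $\delta$ so small that $\sigma>t_1$.

For each suffix $w'$ of a word of $\cV$, including the empty suffix, consider the law of $w'\omega$, where $\omega$ has law $\nu$. Let $\nu^*$ be the sum of these finitely many laws. If $\nu[u]>0$, then the $\nu$-conditional law of the letters that follow $u$ is a convex combination of them. Hence $\nu^*$ dominates $\nu$. The measure $\pi_{f^0}\nu^*$ is a finite sum of diffeomorphic images of $\pi_{f^0}\nu$, so its correlation dimension is at least $\sigma>t_1$.

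Apply Lemma \ref{lem:BC} with $t_1$ in place of $t$, with $\eps=(t_1-t)/2$, and with the constant functions $a_v=\nu[v]$. By \eqref{eq:red1}, for all $f\in U$ outside a $D$-null set we have $\widehat{\pi_f\nu}(\xi)=O_f(|\xi|^{-t/2})$. The measure $\pi_f\nu$ is supported on $F_f$, so $\Fd F_f\ge t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:set}]
Let $t>0$ be rational. The neighbourhoods given by Theorem \ref{thm:poly} cover the set $\{f\in\cX:\Hd F_f>t\}$. The $C^3$ topology is second countable, so countably many of them suffice. Hence, outside a negligible set, $\Hd F_f>t$ implies $\Fd F_f\ge t$. Take the union of these negligible sets over $t$ and use \eqref{eq:ceiling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Fix $(f^0,p^0,s^0)$, and let $\mu^0$ and $P^0$ be the corresponding measure and number in \eqref{eq:gibbs}. Let $0<t<\dim_2\mu^0$ and $0<\eps<1$. By \eqref{eq:gibbs}, the formula
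$$\nu[v]:=e^{-|v|P^0}p^0_v\int|(f^0_v)'|^{s^0}\,d\mu^0$$
defines a probability measure on $\Sigma$ with $\pi_{f^0}\nu=\mu^0$. By \eqref{eq:dist}, $\nu$ is dominated by a constant multiple of itself. So Lemma \ref{lem:BC} is available for this $\nu$.

By \eqref{eq:dist} and \eqref{eq:close}, we can shrink $U$ and choose a compact cube $V\subset(0,\infty)^k\times\R$ centred at $(p^0,s^0)$ such that
\begin{equation}\label{eq:compare}
L^{-1}T^{-\eps}\,\nu[v]\le e^{-nP^0}p_v|f_v'(y)|^s\le L\,T^\eps\,\nu[v]
\end{equation}
for all $f\in U$, $(p,s)\in V$, $y\in I$, $T\ge2$ and $v\in\cA^n$, with a fixed constant $L$. Put
$$a_v(f;y,p,s):=T^{-\eps}e^{-nP^0}p_v|f_v'(y)|^s.$$
These functions satisfy \eqref{eq:amp} by Proposition \ref{prop:smooth}(2). The derivatives of $\log a_v$ in $y,p,s$ are $O(n)$, and $\sum_va_v\le L$. Thus the Lipschitz hypothesis of Lemma \ref{lem:BC} holds too.

Let $\mu=\mu_{f,p,s}$ with $f\in U$ and $(p,s)\in V$. Formula \eqref{eq:red2} at $\xi=0$ and the lower bound in \eqref{eq:compare} give $e^{-nP}\le LT^\eps e^{-nP^0}$. Hence, for $\xi\in[T,2T]$,
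$$|\widehat\mu(\xi)|\le L\,T^{2\eps}\max_y|Z_T(f;\xi,y,p,s)|.$$
By Lemma \ref{lem:BC}, for all $f\in U$ outside a $D$-null set we have $\Fd\mu_{f,p,s}\ge t-6\eps$ for every $(p,s)\in V$.

For rational $t$ and $\eps$, countably many of the sets $U\times\operatorname{int}V$ cover the set of triples $(f,p,s)$ with $\dim_2\mu_{f,p,s}>t$. Let $\cN$ be the union of all the resulting exceptional sets, over all such $t$ and $\eps$. Then $\cN$ is negligible, and for $f\notin\cN$ we have $\Fd\mu_{f,p,s}\ge\dim_2\mu_{f,p,s}$ for all $p$ and $s$. The reverse inequality is \eqref{eq:ceiling}.
\end{proof}

\section{Proofs of the transversality estimates}\label{sec:prooftrans}

The proof of Proposition \ref{prop:trans} distinguishes two cases. A perturbation of the maps changes the length of a cylinder of depth $N$ at a relative rate that can be of order $N$. If $\Phi$ is not too small, this effect alone moves $\Phi$ fast enough. If $\Phi$ is small, the effect is harmless. We then perturb by a bump function that sees the points of only one cell, $m$ letters before the end of $u$. We place the bump where orbits cannot return quickly, so that their other visits to it contribute little.

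\subsection{The first variation}
Let $f\in U_0$. It is convenient to write a direction $h$ as $h_j=f_j'g_j$, and then to write $\nabla_g$ for $\partial_h$. We identify a single function $g$ with the tuple $(g,\dots,g)$.

For a word $u$ of length $N$ and $x\in I$, define the \emph{orbit} of $x$ along $u$ by $x_N=x$ and $x_{\ell-1}=f_{u_\ell}(x_\ell)$. The chain rule gives
\begin{equation}\label{eq:var}
\nabla_gf_u(x)=\sum_{\ell=1}^Nf'_{u|\ell}(x_\ell)\,g_{u_\ell}(x_\ell).
\end{equation}
In particular $|\nabla_gf_u|\le C\|g\|_{C^0}$. We differentiate \eqref{eq:var} in $x$ and use $f'_{u|\ell}(x_\ell)\,dx_\ell/dx=f_u'(x)$. This gives
\begin{equation}\label{eq:beta}
(\nabla_gf_u)'=f_u'\,\beta_{u,g},\qquad\beta_{u,g}(x):=\sum_{\ell=1}^N\big(g'_{u_\ell}+\gamma_{u|\ell}\,g_{u_\ell}\big)(x_\ell).
\end{equation}
By \eqref{eq:nonlin} and the bound $|dx_\ell/dx|\le\lambda^{N-\ell}$, we have
\begin{equation}\label{eq:betabounds}
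|\beta_{u,g}(x)|\le\sum_{\ell=1}^N|g_{u_\ell}'(x_\ell)|+CN\|g\|_{C^0},\qquad|\beta_{u,g}'(x)|\le C\|g\|_{C^2}.
\end{equation}
Let $g^0(x)=e^{bx}$, where $b-1$ is an upper bound for all the $|\gamma_w|$ with $f\in U_0$. For this function every term of the sum in \eqref{eq:beta} is at least $1$, so
\begin{equation}\label{eq:g0}
\beta_{u,g^0}\ge N.
\end{equation}

\begin{lemma}\label{lem:linear}
If $z_1,\dots,z_{2q}$ lie in a subinterval of $I$ of length at most $d$, then
$$\sum_i\epsilon_i\nabla_gf_u(z_i)=\beta_{u,g}(z_1)\sum_i\epsilon_if_u(z_i)+O\big(q\,\|g\|_{C^2}\,r_u(f)\,d^2\big).$$
\end{lemma}

\begin{proof}
By \eqref{eq:beta} and \eqref{eq:betabounds}, the function $\nabla_gf_u-\beta_{u,g}(z_1)f_u$ has derivative $O(\|g\|_{C^2}r_u(f)d)$ on the subinterval. Now use $\sum_i\epsilon_i=0$.
\end{proof}

\subsection{Intervals without short returns}

\begin{lemma}\label{lem:classes}
There is a constant $C_1$ with the following property. Let $0<\rho<1/4$ and $n_0\in\N$, and let $m$ be large enough in terms of $n_0$ and $f^0$. For each $B\in\cA^m$, the indices can be partitioned into at most $C_1\log(1/\rho)$ classes so that every class $\cC$ with more than one element satisfies:
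\begin{enumerate}
\item the cells $Q_\iota$, $\iota\in\cC$, are at mutual distance at least $\rho$;
\item there is a closed interval $J\subset I$ that contains every point of $I$ within distance $\rho r_B$ of $\bigcup_{\iota\in\cC}f_B^0(Q_\iota)$, and such that $f^0_w(J)\cap J=\varnothing$ for $1\le|w|\le n_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be the finite set of fixed points of the maps $f_w^0$ with $1\le|w|\le n_0$. For these maps
\begin{equation}\label{eq:move}
|f^0_w(x)-x|\ge(1-\lambda)\dist(x,Y),\qquad x\in I.
\end{equation}
Let $\Delta>0$ be a lower bound for the distances between distinct points of $Y$, and suppose that $\lambda^m\le\Delta/3$. Let $z$ be a point of $Y$ closest to the interval $f_B^0(I)$. This interval has length at most $r_B\le\Delta/3$, so all other points of $Y$ are at distance at least $\Delta/3\ge r_B$ from it. Choose $x^*\in I$ so that $f_B^0(x^*)$ is the point of $f_B^0(I)$ closest to $z$. By \eqref{eq:dist},
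\begin{equation}\label{eq:far}
\dist(f_B^0(x),Y)\ge C_0^{-1}r_B|x-x^*|,\qquad x\in I.
\end{equation}

Fix an integer $H$ with $(1-\lambda)(H/C_0-1)>3$. The $O(H)$ indices with $\dist(Q_\iota,x^*)<6H\rho$ form singleton classes. We group the others according to the side of $x^*$ on which $Q_\iota$ lies, and according to the dyadic range $[d,2d)$, with $d=6H\rho\,2^a$ and $a\ge0$, that contains $\dist(Q_\iota,x^*)$. We cut each range into $2H$ equal parts, and finally we sort the indices by their residue modulo $4$. This produces $O(H\log(1/\rho))$ classes, and the last step ensures (1).

Let $W$ be the convex hull of the cells of one of these classes. Then
$$\rho\le|W|\le\frac d{2H}+3\rho\le\frac dH,\qquad\dist(W,x^*)\ge d\ge H|W|.$$
Let $J$ be the set of points of $I$ within distance $r_B|W|$ of $f_B^0(W)$. It has length at most $3r_B|W|$, and $\dist(J,Y)\ge(H/C_0-1)r_B|W|$ by \eqref{eq:far}. By \eqref{eq:move}, each $f_w^0$ with $1\le|w|\le n_0$ moves every point of $J$ by more than the length of $J$. This proves (2).
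\end{proof}

\subsection{Proof of Proposition \ref{prop:trans}}
Given $q$ and $\rho$, we choose $n_0$ large in terms of $q$ and $\rho$, and then $m$ large in terms of $q$ and $n_0$. The requirements are those of Lemma \ref{lem:classes} and those stated at the end of Case 2 below. Let $\cP_B$ be the partitions of Lemma \ref{lem:classes}. A tuple in a singleton class is paired, so we may ignore such classes.

For $B\in\cA^m$, put $\delta_B=\rho r_B/(4C_0)$. For each index $\iota$, choose a smooth function $g^{B,\iota}:I\to[0,1]$ that equals $1$ within distance $\delta_B$ of $f_B^0(Q_\iota)$, vanishes at distance $2\delta_B$ or more from it, and satisfies
\begin{equation}\label{eq:bump}
\|g^{B,\iota}\|_{C^1}\le C(\rho r_B)^{-1},\qquad\|g^{B,\iota}\|_{C^2}\le C(\rho r_B)^{-2}.
\end{equation}
Let $\cG$ be the finite set consisting of these functions and $g^0$. Using \eqref{eq:close}, choose $U$ so that the following hold for all $f\in U$ and $B\in\cA^m$:
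\begin{enumerate}
\item[(a)] $|f_v-f_v^0|\le\delta_B$ on $I$ for all words $v$;
\item[(b)] $r_B/2\le r_B(f)\le2r_B$;
\item[(c)] $f_w(J)\cap J=\varnothing$ for $1\le|w|\le n_0$ and each of the finitely many intervals $J$ of Lemma \ref{lem:classes}.
\end{enumerate}

Now let $f,y,u,B$ and $v_1,\dots,v_{2q}$ be as in the proposition. Put
$$N=|u|,\qquad R=r_u(f),\qquad\Phi=\Phi(f),\qquad\Gamma=qR+N|\Phi|.$$
Write $v_i=uv_i'$ and $y_i=f_{v_i'}(y)$, so that $\Phi=\sum_i\epsilon_if_u(y_i)$. Then
$$\nabla_g\Phi=\sum_i\epsilon_i\nabla_gf_u(y_i)+\sum_i\epsilon_if_u'(y_i)\,\nabla_gf_{v_i'}(y).$$
The second sum is $O(q\|g\|_{C^0}R)$. Lemma \ref{lem:linear} with $d=1$ therefore gives
\begin{equation}\label{eq:main}
\nabla_g\Phi=\beta_{u,g}(y_1)\,\Phi+O(q\|g\|_{C^2}R).
\end{equation}
Together with \eqref{eq:betabounds}, this shows that
\begin{equation}\label{eq:upper}
|\nabla_g\Phi|\le C_2\|g\|_{C^2}\,\Gamma\qquad\text{for all }g\in C^\infty(I)^k.
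\end{equation}
We claim that
\begin{equation}\label{eq:lower}
|\nabla_g\Phi|\ge\Gamma/2\qquad\text{for some }g\in\cG.
\end{equation}

\smallskip
\noindent\emph{Case 1: $N|\Phi|\ge C_3qR$.} By \eqref{eq:main} and \eqref{eq:g0}, we have $|\nabla_{g^0}\Phi|\ge N|\Phi|-CqR$. We fix $C_3=2C+1$, and \eqref{eq:lower} follows.

\smallskip
\noindent\emph{Case 2: $N|\Phi|<C_3qR$.} The indices $\iota_i=\iota(w_i)$ are not paired, so there is an index $\iota$ for which
$$\sum_{i:\ \iota_i=\iota}\epsilon_i\quad\text{is a non-zero integer.}$$
Take $g=g^{B,\iota}$, and let $J$ be the interval attached to the class that contains the $\iota_i$. Then $\supp g\subset J$. Write $u=u'B$, $N'=|u'|\ge1$ and $R'=r_{u'}(f)$. By (b) we have $R\le2r_BR'$. Let $(x^i_\ell)$ be the orbit of $y$ along $v_i$. By \eqref{eq:var},
\begin{equation}\label{eq:levels}
\nabla_g\Phi=\sum_i\epsilon_i\sum_{\ell=1}^{|v_i|}f'_{v_i|\ell}(x^i_\ell)\,g(x^i_\ell).
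\end{equation}

By (a), the point $x^i_{N'}=f_{Bv_i'}(y)$ lies within distance $\delta_B$ of $f_B^0(Q_{\iota_i})$. In particular it lies in $J$. The images under $f_B^0$ of distinct cells of the class are at distance at least $\rho r_B/C_0=4\delta_B$. Hence $g(x^i_{N'})$ equals $1$ if $\iota_i=\iota$, and $0$ otherwise. By (c), two visits of an orbit to $J$ are more than $n_0$ steps apart. So the terms of \eqref{eq:levels} with $0<|\ell-N'|\le n_0$ vanish, and three groups of terms remain.

\smallskip
\emph{The level $\ell=N'$.} The points $x^i_{N'}$ lie in $f_B(I)$, an interval of length at most $2r_B$. By \eqref{eq:nonlin}, $f'_{u'}$ varies by $O(r_BR')$ on this interval. The contribution of this level is thus
$$\sum_{i:\ \iota_i=\iota}\epsilon_if'_{u'}(x^i_{N'}),\qquad\text{which has modulus at least }R'\big(C_0^{-1}-Cq\,r_B\big).$$

\emph{The levels $\ell>N'+n_0$.} Here $|f'_{v_i|\ell}|\le R'\lambda^{\ell-N'}$, so these levels contribute $O(q\lambda^{n_0}R')$.

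\smallskip
\emph{The levels $\ell<N'-n_0$.} We may assume that there are such levels. Write $u=u''u'''$ with $|u''|=N'-n_0-1$, and put $z_i=x^i_{|u''|}$. By \eqref{eq:var}, the contribution of these levels is $\sum_i\epsilon_i\nabla_gf_{u''}(z_i)$. The points $z_i$ lie in $f_{u'''}(I)$, which has length at most
$$d:=r_{u'''}(f)\le2\lambda^{n_0}r_B.$$
Moreover $r_{u''}(f)\,d\le C_0R\le2C_0r_BR'$ and $\sum_i\epsilon_if_{u''}(z_i)=\Phi$. By Lemma \ref{lem:linear} and \eqref{eq:bump}, the contribution equals
$$\beta_{u'',g}(z_1)\,\Phi+O\big(q\rho^{-2}\lambda^{n_0}R'\big).$$
At most $N/n_0$ of the points $x^1_\ell$ with $1\le\ell\le|u''|$ lie in $J$. So \eqref{eq:betabounds} and \eqref{eq:bump} give
$$|\beta_{u'',g}(z_1)|\le CN\Big(\frac1{n_0\rho\,r_B}+1\Big).$$
Since $N|\Phi|<C_3qR\le2C_3q\,r_BR'$, it follows that
$$|\beta_{u'',g}(z_1)\,\Phi|\le CqR'\Big(\frac1{n_0\rho}+r_B\Big).$$

\smallskip
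Adding the three contributions and using $r_B\le\lambda^m$, we obtain
$$|\nabla_g\Phi|\ge R'\bigg(\frac1{C_0}-Cq\Big(\lambda^m+\frac{\lambda^{n_0}}{\rho^2}+\frac1{n_0\rho}\Big)\bigg).$$
We choose $n_0$ and then $m$ so large that the outer bracket is at least $1/(2C_0)$, and so that $1/(4C_0\lambda^m)\ge(1+C_3)q$. Then
$$|\nabla_g\Phi|\ge\frac{R'}{2C_0}\ge\frac R{4C_0\lambda^m}\ge(1+C_3)qR\ge\Gamma.$$
This completes the proof of \eqref{eq:lower}.

\smallskip
It remains to replace the directions in $\cG$ by polynomial ones. Polynomials are dense in $C^2(I)$. For each $g\in\cG$ we can therefore choose a tuple of polynomials $h^g$ with
$$\max_j\big\|h^g_j/(f_j^0)'-g\big\|_{C^2}<\frac1{4C_2}.$$
After shrinking $U$ in the $C^3$ topology, the same inequality holds with any $f\in U$ in place of $f^0$. Let $D$ be the largest degree that occurs among the $h^g$. For the function $g$ of \eqref{eq:lower}, linearity and \eqref{eq:upper} give
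$$|\partial_{h^g}\Phi|\ge\Gamma/2-\Gamma/4\ge R/4.$$
The proposition follows with $c_1=\big(4\max_{g\in\cG}\|h^g\|_{C^2}\big)^{-1}$. \qed

\subsection{Proof of Proposition \ref{prop:smooth}}
Put $\Psi_v(h,x)=(f+h)_v(x)$. We first show that each derivative $\partial^\alpha\Psi_v$, taken now in all the variables $(h,x)$, is bounded on $K\times I$ uniformly in $v$. For a letter $j$ we have $\Psi_{jv}(h,x)=\Psi_j(h,\Psi_v(h,x))$. Hence, for $|\alpha|\ge1$,
$$\partial^\alpha\Psi_{jv}=(\partial_x\Psi_j)(h,\Psi_v)\,\partial^\alpha\Psi_v+\Theta_\alpha,$$
where $\Theta_\alpha$ is a fixed polynomial in derivatives of $\Psi_j$ and in derivatives of $\Psi_v$ of order less than $|\alpha|$. Since $|\partial_x\Psi_j|\le\lambda<1$, the bound follows by induction on $|\alpha|$ and, for fixed $\alpha$, on $|v|$.

Consequently $\log|\partial_x\Psi_v|$ is a sum of $|v|\le n$ functions whose derivatives of each order are uniformly bounded. Exponentiating, we get
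\begin{equation}\label{eq:exp}
\big|\partial^\alpha|\partial_x\Psi_v|^s\big|\le C_\alpha n^{|\alpha|}|\partial_x\Psi_v|^s\qquad\text{for }|s|\le\max\{s_0,1\},
\end{equation}
which gives (2). For (1), write $v_i=uv_i'$ and $y_i(h)=\Psi_{v_i'}(h,y)$. As $\sum_i\epsilon_i=0$, we have
$$\Phi(f+h)=\sum_i\epsilon_i\big(\Psi_u(h,y_i(h))-\Psi_u(h,0)\big)=\sum_i\epsilon_i\,y_i(h)\int_0^1(\partial_x\Psi_u)(h,\tau y_i(h))\,d\tau.$$
The functions $y_i$ have uniformly bounded derivatives of each order. Now (1) follows from the chain rule and \eqref{eq:exp} with $s=1$. \qed

\end{document}
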